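\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=27mm]{geometry}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\hyp}{\mathbb H^2}
\newcommand{\AdS}{\mathrm{AdS}^{2,1}}
\newcommand{\cT}{\mathcal T}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\ML}{\mathcal{ML}}
\newcommand{\Ar}{\mathsf A}
\newcommand{\tS}{\widetilde S}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Hess}{Hess}

\title[Anti-de Sitter spacetimes with particles]{On anti-de Sitter spacetimes with particles and arbitrary convex boundary}
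\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $S$ be a closed oriented surface with marked points $p_i$ carrying angles $\theta_i\in(0,\pi)$. Consider two metrics on $S$ which have curvature at most $-1$, in the sense of Alexandrov and Reshetnyak, away from the marked points, and total angle at least $\theta_i$ at $p_i$. We show that they are induced on the boundary of exactly one convex, globally hyperbolic anti-de Sitter spacetime with particles of angles $\theta_i$. Neither smoothness nor strict convexity is assumed.

The case of smooth metrics of curvature $K<-1$ without particles is a recent theorem of Prosanov--Schlenker--Smith. Their proof realizes the universal cover as a convex subset of anti-de Sitter space, which is not possible when particles are present. We rely instead on a monotonicity property of lengths along earthquake paths.
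\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main results}
Let $S$ be a closed oriented surface, let $P=\{p_1,\dots,p_n\}$ be a finite, possibly empty, subset, and write $\dot S:=S\setminus P$. Fix angles $\theta_i\in(0,\pi)$ such that
\[
\Ar:=-2\pi\chi(S)+\sum_i(2\pi-\theta_i)>0 .
\]
All isotopies fix $P$. We write $\cT$ for the Teichm\"uller space of hyperbolic metrics with cone angle $\theta_i$ at $p_i$. These metrics have area $\Ar$.

In a Kleinian chart, $\AdS$ is the set of $(y_0,y)\in\R\times\R^2$ with $|y|^2-y_0^2<1$. Replacing $\R^2$ by the flat cone of angle $\theta$ gives the local model of a \emph{particle} of angle $\theta$.

\begin{definition}
Consider a globally hyperbolic anti-de Sitter structure on $S\times\R$ with a particle of angle $\theta_i$ along each line $\{p_i\}\times\R$.
\begin{itemize}
\item A Cauchy surface is \emph{future-convex} if, near each of its points and in a Kleinian chart centred there, it is the graph of a convex function with Lipschitz constant less than $1$. On a cone, convex means locally convex off the vertex and minimal at the vertex. Reversing time defines \emph{past-convex} surfaces.
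\item The structure is a \emph{spacetime} if it contains a convex Cauchy surface orthogonal to the particles and is maximal under inclusion.
\end{itemize}
\end{definition}

These are the convex GHM manifolds of Bonsante--Schlenker \cite{BS}. Each is determined by two points of $\cT$, its \emph{left} and \emph{right metrics}. Any compact, globally hyperbolic anti-de Sitter manifold with such particles and with convex spacelike boundary lies in a unique spacetime (see Section \ref{ss:convex}). A convex surface carries an induced length metric, and the metrics which arise are the following.

\begin{definition}
Let $\cC$ be the set of length metrics on $S$ which, for some conformal structure, are given near each point by
\[
e^{2v}|z|^{\theta/\pi-2}|dz|^2,\qquad v\text{ subharmonic},\qquad \Delta v\geq e^{2v}|z|^{\theta/\pi-2}\ \text{ as distributions}.
\]
Here $z$ is a coordinate centred at the point, $\theta=\theta_i$ at $p_i$, and $\theta=2\pi$ elsewhere. Such a metric is \emph{regular} if $v$ and the curvature $K$ are continuous, are smooth off $P$, have bounded derivatives of all orders with respect to $\log z$ near $P$, and if $K<-1$ on all of $S$.
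\end{definition}

In Reshetnyak's theory \cite{Res}, membership of $\cC$ is the analytic way of saying that the metric has bounded integral curvature, curvature at most $-1$ off $P$, and total angle at least $\theta_i$ at $p_i$. Our main result solves the inverse problem for all such metrics. Embeddings and isometries are always understood to respect the markings.

\begin{theorem}\label{thm:main}
For all $d_-,d_+\in\cC$ there exist a spacetime $M$ and isometric embeddings of $(S,d_-)$ and $(S,d_+)$ onto a future-convex surface $\Sigma_-$ and a past-convex surface $\Sigma_+$ of $M$. The spacetime and the two embeddings are unique up to isometry.

If $d_-$ and $d_+$ are hyperbolic and define the same point of $\cT$, then $\Sigma_-=\Sigma_+$ is totally geodesic. Otherwise $\Sigma_-$ and $\Sigma_+$ bound a convex domain homeomorphic to $S\times[-1,1]$.
\end{theorem}

\noindent Theorem \ref{thm:main} is proven in Section \ref{ss:general}. The class of metrics cannot be enlarged, since the induced metric of every convex surface belongs to $\cC$ (Lemma \ref{lem:smooth}). We do not treat particles of angle $\pi$ or more.

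On the way we solve the corresponding problem for a single surface.

\begin{theorem}\label{thm:one}
For all $d\in\cC$ and $\rho\in\cT$ there is, up to isometry, exactly one isometric embedding of $(S,d)$ onto a past-convex surface in a spacetime with right metric $\rho$. If $d$ is regular, this surface is smooth and strongly convex off the particles, and is orthogonal to them. The same holds for future-convex surfaces.
\end{theorem}

\noindent Theorem \ref{thm:one} is proven in Section \ref{ss:onegeneral}. Its regularity statement applies to each of the surfaces in Theorem \ref{thm:main}. At the other extreme, hyperbolic metrics give the boundary of the convex core.

\begin{corollary}\label{cor:core}
The induced metrics on the two boundary components of the convex core define a bijection from the set of marked spacetimes onto $\cT\times\cT$.
\end{corollary}

\subsection{Context and related work}
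Suppose first that $P$ is empty. For smooth metrics with $K<-1$, existence in Theorem \ref{thm:main} is due to Tamburelli \cite{Tam}. Uniqueness is the main theorem of Prosanov--Schlenker--Smith \cite{PSS}, which is our starting point. For polyhedral metrics, Prosanov \cite{Pro} proved existence, and uniqueness on an open set of metrics. Labeni \cite{Lab} realized every CAT$(-1)$ metric in a Fuchsian spacetime, and the problem for two CAT$(-1)$ metrics is raised by Bonsante--Seppi in \cite{BSe}. Corollary \ref{cor:core} becomes the conjecture of Mess \cite{Mes} on induced metrics, where existence is due to Diallo \cite[Appendix]{BDMS}. Its hyperbolic analogue was recently proven by Dular--Schlenker \cite{DS}. For smooth metrics with $K<-1$, Theorem \ref{thm:one} is due to Tamburelli \cite{Tam} and Chen--Schlenker \cite{CS2}.

Spacetimes with particles were studied by Krasnov--Schlenker \cite{KS} and classified by Bonsante--Schlenker \cite{BS}. Chen--Schlenker \cite{CS1} foliated the complements of their convex cores by surfaces of constant curvature. For quasi-Fuchsian manifolds with particles, the smooth version of our problem is raised by Lecuire--Schlenker in \cite[Section 7.1]{LS}.

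\subsection{Techniques}
The proof in \cite{PSS} applies a Pogorelov transform to the universal cover and counts the zeros of a vector field on a convex sphere. With particles, the holonomy is in general not discrete and there is no such sphere.

We fix a regular metric $h$ and consider the map $\Phi_h^+:\cT\to\cT$ which sends the right metric of a past-convex embedding of $h$ to its left metric. Future-convex embeddings give a map $\Phi_h^-$, and the problem is to solve $\Phi^+_{h_+}(\rho)=\Phi^-_{h_-}(\rho)$. The main new ingredient is a \emph{twist inequality} (Theorem \ref{thm:twist}): as $\rho$ follows the earthquake along a lamination $\nu$, the length of $\nu$ increases for $\Phi^+_h(\rho)$ and decreases for $\Phi^-_h(\rho)$. With the earthquake theorem, this gives uniqueness for regular metrics. The inequality has a quantitative form which does not depend on the smoothness of $h$. From it we deduce that every solution for general metrics is the limit of the solutions of regular problems.

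Several older ideas are used. Proving uniqueness by following lengths along an earthquake is due to Kerckhoff \cite{Ker1}. For the description of infinitesimal earthquakes by convex functions, see \cite{Mes,BF}. Lemma \ref{lem:energy} is a version of a minimizing property of Trapani--Valli \cite{TV}, and volume is compared with $L^1$-energy in \cite{BST}. The identities \eqref{eq:herglotz} are modelled on Herglotz' integral formula.

\section{Preliminaries}

\subsection{Hyperbolic cone surfaces}\label{ss:cone}
Since all angles are less than $\pi$, the space $\cT$ is a cell with Fenchel--Nielsen coordinates \cite{DP}. Lengths of simple closed curves provide local coordinates, and holonomy embeds $\cT$ as an open subset of the relative character variety (see \cite{Mon}). We identify $Y\in\R^{2,1}$ with the Killing field $x\mapsto Y\times x$ of $\hyp\subset\R^{2,1}$. Then $T_m\cT$ is the space of classes in $H^1(\pi_1\dot S,\R^{2,1})$ which are trivial around each puncture. We fix a Riemannian metric on $\cT$.

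Let $\ML$ be the space of measured laminations on $\dot S$, in which weighted simple closed curves are dense. By \cite[Lemma 1.1 and Section 2]{BS}, each $\nu\in\ML$ has a geodesic realization for each $m\in\cT$, at a distance from $P$ bounded below in terms of the $\theta_i$. The \emph{earthquake theorem} \cite[Theorem 1.2]{BS} states that $\nu\mapsto E^\nu(m)$ is a homeomorphism from $\ML$ to $\cT$, where $E^\nu$ is the left earthquake.

As the leaves stay away from $P$, the usual first variation formulas \cite{Ker1,Ker2} apply. In particular the length $\ell_\nu(m)$, its differential $d\ell_\nu$, and the velocity $e_\nu(m)$ of the flow $E^{t\nu}$ are continuous in $(\nu,m)$. Let $\tS$ be the universal cover of $\dot S$ and $x:\tS\to\hyp$ the developing map. Define $Y^\nu:\tS\to\R^{2,1}$, up to a constant, by
\[
Y^\nu(q)-Y^\nu(p)=\int a\,d\nu .
\]
The integral is over the leaves separating $p$ from $q$, and $a$ is the unit normal of the developed leaf pointing to the side of $p$. A leaf through $p$ or $q$ counts with half its weight. The failure of $Y^\nu$ to be equivariant is a cocycle representing $e_\nu(m)$. If $p$ and $q$ are joined in $\tS$ by a geodesic segment of length $t$, then
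\begin{equation}\label{eq:convex}
-\langle Y^\nu(q)-Y^\nu(p),x(q)\rangle=\int\sin\alpha\,\sinh(t-\tau)\,d\nu\geq0,
\end{equation}
where a leaf crosses the segment with angle $\alpha$ at distance $\tau$ from $p$.

\subsection{Metrics of curvature at most $-1$}
By uniformization \cite{Tro}, the elements of $\cC$ are the metrics $e^{2u}m$, with $m$ a hyperbolic cone metric and $\Delta_mu\geq e^{2u}-1$ on $S$. The maximum principle gives $u\leq0$. Isometries between such metrics are conformal \cite[Section 7]{Res}, so the distance determines $(m,u)$.

For regular metrics $h_j=e^{2u_j}m_j$ and $d=e^{2u}m$, we write $h_j\to d$ if $m_j\to m$ smoothly, $m_j=m$ near $P$, and $u_j\to u$ in $L^1$. Since the Laplacians are bounded measures, $u_j\to u$ in $W^{1,p}$ in conformal charts for all $p<2$, and hence in $W^{1,1}(S,m)$. By Reshetnyak's convergence theorem \cite[Section 7]{Res}, the distances converge uniformly.

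\begin{lemma}\label{lem:approx}
\begin{enumerate}
\item Every $d\in\cC$ is a limit of regular metrics. If $d$ is hyperbolic, these can be taken to be constant multiples of $d$.
\item Any two regular metrics are joined, up to isotopy, by a path of regular metrics.
\item Let $h_j$ be regular and uniformly bilipschitz to a fixed cone metric, with distances converging uniformly to $d$. Then $d\in\cC$. After passing to a subsequence and pulling back by homeomorphisms tending to the identity, $h_j\to d$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Put $u_t:=e^{t\Delta}u-t$, using the heat semigroup of $m$. Jensen's inequality gives $\Delta u_t\geq e^{2u_t+2t}-1$, that is, $K\leq-e^{2t}$. All the functions $\Delta^ku_t$ are continuous on $S$, so interior estimates in the coordinate $\log z$ show that $e^{2u_t}m$ is regular.

(2) The condition $\Delta u>e^{2u}-1$ is convex in $u$, so linear interpolation joins $e^{2u}m$ to $m/2$. Then move $m$ through hyperbolic metrics which are constant near $P$.

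(3) The conformal structures are bounded in $\cT$. After pulling back by uniformly quasiconformal maps, which subconverge to a homeomorphism, we may assume that $m_j\to m$ as required. We have $u_j\leq0$ and $\Delta u_j\geq-1$, and the areas are bounded below. So $u_j$ subconverges in $L^1$ to some $u$ with $\Delta u\geq e^{2u}-1$, and Reshetnyak's theorem identifies $d$ with $e^{2u}m$.
\end{proof}

\subsection{Regular surfaces}
Let $h$ be regular, with Levi-Civita connection $\nabla$ and complex structure $J$. Let $\cL(h)$ be the set of smooth, bounded, positive, self-adjoint fields $B$ on $\dot S$ with
\[
d^\nabla B=0,\qquad\det B=-1-K .
\]
We put $\cH(B):=\int\tr B\,da_h$. Each $B\in\cL(h)$ is the shape operator of an equivariant isometric immersion $f:\tS\to\AdS$, which we may take to be past- or future-convex. As $B$ is bounded, $f$ and its normal converge at each $p_i$. The peripheral holonomy is then the rotation of angle $\theta_i$ about the limiting normal geodesic, and the surface is orthogonal to the resulting particle. We call such surfaces \emph{regular}.

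We use the following facts; see \cite[Theorem 1.4, Proposition 2.6]{BS} and \cite[Sections 2.4 and 3]{CS1}.
\begin{enumerate}
\item[(F1)] A regular surface is a Cauchy surface in a unique spacetime $M$. Its normal flow towards the convex side embeds $S\times[0,\pi/2]$ in $M$, with metric
\[
-dt^2+h\big((\cos t+\sin t\,B)\,\cdot\,,(\cos t+\sin t\,B)\,\cdot\,\big).
\]
The end $t=\pi/2$ is the \emph{dual surface}. It is convex in the opposite direction, with metric $h(B\cdot,B\cdot)$ and shape operator $B^{-1}$.
\item[(F2)] The metrics $m^\pm(B):=h((B\pm J)\cdot,(B\pm J)\cdot)$ lie in $\cT$. The left and right metrics of $M$ are $(m^-,m^+)$ for a past-convex surface and $(m^+,m^-)$ for a future-convex one. Their holonomies are the two components of the holonomy of $M$, and they determine $M$.
\item[(F3)] A strictly future-convex surface orthogonal to the particles lies in the past of the convex core, and a strictly past-convex one lies in its future.
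\end{enumerate}

Let $\cE:=T\dot S\oplus\R N$, with the metric $h$ on the first summand, $\langle N,N\rangle=-1$, and $N\times V=JV$. For $A=B\pm J$, the formulas
\begin{equation}\label{eq:conn}
D_XV=\nabla_XV+h(AX,V)N,\qquad D_XN=AX
\end{equation}
define a flat metric connection $D^\pm$ on $\cE$. In a parallel trivialization over $\tS$, the section $N$ is the developing map of $m^\pm$. The two trivializations are given by left and right translation in $\AdS=\mathrm{PSL}(2,\R)$; see \cite{KS} and \cite[Section 2]{PSS}. Thus the inclusion $T\dot S\subset\cE$ reads $f^{-1}df$ in one and $df\,f^{-1}$ in the other. The pair of developing maps gives the normal geodesic, viewed as a point of $\hyp\times\hyp$.

Small circles about $P$ have length tending to $0$. The divergence theorem therefore holds for bounded vector fields with no contribution from $P$, and we use this without comment.

\subsection{Convex surfaces}\label{ss:convex}
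Let $q$ be a point on the concave side of a convex surface, not lying on a particle. A longest causal curve from $q$ to the surface exists by global hyperbolicity, and it avoids the particles. Indeed, at an interior point on a particle it would have a corner within a sector of angle less than $\pi$. If it ended on a particle, moving its end point radially towards $q$ would lengthen it.

\begin{lemma}\label{lem:length}
If uniformly spacelike convex graphs converge uniformly, then so do their induced length metrics.
\end{lemma}

\begin{proof}
The metrics are uniformly bilipschitz to those of the charts, so small balls about the particles can be neglected. Let $c$ be a Lipschitz curve in the limit graph. At almost every time, $\dot c$ lies in every support plane at $c$. Support planes of the approximating graphs, at points tending to $c(t)$, accumulate only on support planes at $c(t)$. By dominated convergence, the lengths of the curves with the same projection as $c$ therefore converge to that of $c$.

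Near such a time, Cauchy--Schwarz in a spacelike plane also gives $|\xi||\dot c(t)|\geq(1-o(1))\langle\xi,\dot c(t)\rangle$ for all $\xi$ in these support planes. Integrating this and applying Vitali's covering theorem shows that length is lower semicontinuous along any uniformly Lipschitz curves converging to $c$. The two statements together prove the lemma.
\end{proof}

\begin{lemma}\label{lem:smooth}
Every convex surface $\Sigma$ is a uniform limit of uniformly spacelike regular surfaces in the same manifold. Consequently its induced metric belongs to $\cC$.
\end{lemma}

\begin{proof}
Consider the surface at a small distance $\epsilon$ from $\Sigma$ on the concave side. At each point off the particles, it is supported by the surface at distance $\epsilon$ from a support plane of $\Sigma$, whose principal curvatures equal $\tan\epsilon$. Its local graph functions $v$ are therefore uniformly convex.

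At a particle this gives $v\geq v(0)+2c|y|^2$ for some $c>0$, and we replace $v$ by $\max(v,v(0)+\delta+c|y|^2)$ with $\delta$ small. The surface is now regular near the particles. The remaining compact part is smoothed one chart at a time, by mollification and regularized maxima, as in \cite{GW}.

Away from the particles, the tangent planes of these surfaces accumulate on support planes of $\Sigma$. Near a particle, $|\nabla v|$ has no interior maximum because $\nabla v$ is a local diffeomorphism. So the surfaces are uniformly spacelike. The last assertion follows from Lemmas \ref{lem:length} and \ref{lem:approx}(3).
\end{proof}

This construction only uses a neighbourhood of $\Sigma$. By \cite[Proposition 2.6]{BS}, any globally hyperbolic neighbourhood of a convex surface therefore embeds in a unique spacetime.

\section{Compactness}

\subsection{Total mean curvature}

\begin{lemma}\label{lem:energy}
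Let $B\in\cL(h)$, let $A$ be $B$ or $B\pm J$, and put $k:=h(A\cdot,A\cdot)$. If $\phi:(S,h)\to(S,k)$ is a homeomorphism isotopic to the identity and locally Lipschitz on $\dot S$, then
\[
\cH(B)\leq2\int\|d\phi\|\,da_h .
\]
In particular, $\cH(B)$ is bounded when the conformal class of $h$ and one of $m^\pm(B)$ range over compact sets.
\end{lemma}

\begin{proof}
The metric $k$ has connection $A^{-1}\nabla A$ and curvature $K/\det A<0$. Exhaust $(\tS,k)$ by smooth closed discs. These are CAT$(0)$ \cite{ABB}, and hence so is the completion of $(\tS,k)$.

For $p,q\in\tS$, let $X(p,q)$ be the initial velocity of the geodesic from $p$ to $q$ parametrized by $[0,1]$. It is $1$-Lipschitz in $q$. As a function of $p$, it is minus the gradient of $\frac12d_k(\cdot,q)^2$, whose Hessian is at least the identity. Write this Hessian as $A^{-1}HA$, where $H\geq1$ is $h$-self-adjoint. Then, as distributions,
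\[
\dv_h\big(AX(\cdot,q)\big)=-\tr(HA)=-\tr(HB)\leq-\tr B .
\]
The field $X_\phi(p):=X(p,\tilde\phi(p))$ descends to a bounded field on $\dot S$. The chain rule, justified by first mollifying $X$ in $p$, gives $\dv_h(AX_\phi)\leq-\tr B+2\|d\phi\|$. Integrating proves the inequality.

For the last assertion, take $\phi$ uniformly Lipschitz for the hyperbolic metric conformal to $h$, and use $u\leq0$.
\end{proof}

\begin{lemma}\label{lem:two}
Let $\Sigma_-$ and $\Sigma_+$ be regular future- and past-convex surfaces in one spacetime, with data $(h_\pm,B_\pm)$. If $h_-$ and $h_+$ are $L$-bilipschitz by a map isotopic to the identity, then $\cH(B_\pm)\leq C(L)$.
\end{lemma}

\begin{proof}
Let $\Sigma^*$ be the dual of $\Sigma_+$. The surfaces $\Sigma_-$ and $\Sigma^*$ are future-convex and have area at most $\Ar$. Their total mean curvatures are $\cH(B_-)$ and $\cH(B_+)$. Almost every point in the past of either surface is reached by a longest geodesic, which is normal and stops no later than its first focal point. Along it, the Jacobian $\det(\cos t-\sin t\,B)$ is at most $\cos^2t$, and $t<\pi/2$. So the past of either surface has volume at most $\pi\Ar/4$.

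Let $\Sigma$ be one of these two surfaces, with shape operator $B$, and let $\Sigma'$ be the other. Let $U$ be the part of $\Sigma$ in the past of $\Sigma'$. By (F1) and (F3), the future normal at each point of $U$ meets $\Sigma'$ at a time $\tau<\pi/2$. This defines a homeomorphism $\phi_U$ from $U$ onto the part of $\Sigma'$ in the future of $\Sigma$, with $\|d\phi_U\|\leq1+\sin\tau\tr B$. The region swept out lies in the past of $\Sigma'$ and has volume at least $\frac12\int_U\sin^2\tau\tr B$. By Cauchy--Schwarz,
\[
\int_U\|d\phi_U\|\leq\Ar+\sqrt{\pi\Ar\,\cH(B)/2}.
\]
In dimension two, $\phi_U^{-1}$ has the same integral.

One of these two maps, the inverse of the other, and the identity on $\Sigma_-\cap\Sigma^*$ together form a homeomorphism $\phi:\Sigma_-\to\Sigma^*$ respecting the markings. It is locally Lipschitz off $P$, being locally a continuous selection of two smooth maps. Precompose it with the bilipschitz map and apply Lemma \ref{lem:energy} with $A=B_+$. This gives
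\[
\cH(B_+)\leq CL\Big(1+\sqrt{\cH(B_+)}+\sqrt{\cH(B_-)}\Big).
\]
The same bound holds for $\cH(B_-)$ by symmetry, and adding the two proves the lemma.
\end{proof}

\subsection{Local estimates}

\begin{lemma}\label{lem:limit}
Let $h_j\to d$, and let $B_j\in\cL(h_j)$ with $\cH(B_j)$ bounded. After passing to a subsequence and composing with isometries, the following hold.
\begin{enumerate}
\item Near each point of $S$, the surfaces are uniformly spacelike graphs over a fixed disc in the plane or the cone.
\item The immersions $f_j$ converge to an isometric embedding of $(S,d)$ onto a convex surface in a spacetime, and the left and right metrics converge to those of this spacetime. If $\cH(B_j)\to0$, the limit is totally geodesic.
\item The $h_j$ are uniformly bilipschitz to a fixed cone metric, by maps isotopic to the identity.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $p\in S$ and a disc about $p$ containing no other point of $P$. The distances converge, so this disc contains the $h_j$-ball about $p$ of some fixed radius $4r$. Apply the coarea formula to a smoothing of the distance to $p$. This gives a Jordan curve $\Gamma_j$ in the disc, surrounding the ball of radius $r$, with $\int_{\Gamma_j}(1+\tr B_j)\leq C$. Its lengths for $m^\pm(B_j)$ are therefore bounded.

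The developing maps are open. So if $p\notin P$, they send the interior of $\Gamma_j$ to sets of bounded diameter. If $p=p_i$, consider the distance from the developed point to the centre of the peripheral rotation. It is bounded on $\Gamma_j$, since the angle $\theta_i$ is fixed. It tends to $0$ at $p$ and has no interior maximum, so it is bounded inside $\Gamma_j$ as well.

In both cases the normal geodesics range over a compact subset of $\hyp\times\hyp$. Timelike geodesics are circles, so the points and normals of $f_j$ range over a compact set. On a smaller ball of fixed radius, the vertical projection in a Kleinian chart centred at $f_j(p)$ is thus a uniformly bilipschitz local diffeomorphism. Lifting radial segments inverts it over a fixed disc. This proves (1).

Cover $S$ by finitely many such charts. The graph functions, their parametrizations and the transition isometries subconverge. The limit is a convex surface, isometric to $d$ by Lemma \ref{lem:length}, and it lies in a spacetime by Section \ref{ss:convex}. The holonomies converge, and hence so do the left and right metrics. If $\cH(B_j)\to0$, the limiting graph functions have zero Hessian. This proves (2).

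Finally, patch the converging charts with a partition of unity, as in the proof of the Ehresmann--Thurston theorem, keeping a single chart near each particle. This maps neighbourhoods of the surfaces almost isometrically into the limit spacetime. There they are uniformly spacelike graphs over a fixed regular surface, which gives (3).
\end{proof}

Let $r$ denote the distance to $P$, with $r=1$ if $P$ is empty. We write $C_*^{k,\alpha}$ for the H\"older spaces whose norms are computed on balls of radius proportional to $r$, rescaled to unit size.

\begin{lemma}\label{lem:regcompact}
Let $h$ range over a path as in Lemma \ref{lem:approx}(2), and let $B\in\cL(h)$ with $\cH(B)\leq\Lambda$. Then $B$ is bounded in every $C_*^{k,\alpha}$, and its traceless part tends to $0$ at $P$, both uniformly. The traceless parts thus form a relatively compact subset of $C_*^{1,\alpha}$.
\end{lemma}

\begin{proof}
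The graph functions of Lemma \ref{lem:limit} satisfy
\[
\det D^2v=(-1-K)\,\Theta(y,v,\nabla v),
\]
where $\Theta$ is smooth and positive, with $\Theta(0,0,0)=1$. In dimension two, bounded convex solutions with right-hand side pinched between positive constants are strictly convex, by Alexandrov and Heinz. They then satisfy Caffarelli's interior $C^{1,\alpha}$ estimate and, as the right-hand side is now H\"older, his $C^{2,\alpha}$ estimate \cite{Fig}. Schauder theory bounds all higher derivatives away from $P$.

At a particle of angle $\theta$ we have $0\leq v=o(|y|)$, and $v$ increases along rays. Suppose that $v>\lambda s^2$ on the circle $|y|=s$. For small $\epsilon$, the function $v-\epsilon|y|-\lambda|y|^2$ then has a negative interior minimum off the vertex. There $D^2v\geq2\lambda$, so $\lambda$ is bounded. Hence the circle contains a point where $v\leq Cs^2$.

Since $\theta<\pi$, there is a geodesic loop around the vertex based at this point. It meets every ray at radius at least $s\cos(\theta/2)$, and $v\leq Cs^2$ along it by convexity. Therefore $v\leq C'|y|^2$. The interior estimates, applied to $s^{-2}v(sy)$, give the bounds in $C_*^{k,\alpha}$.

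Any limit of these rescalings as $s\to0$ is, up to a constant factor, a solution of $\det D^2v=1$ on the whole punctured cone with bounded Hessian. It remains to show that $D^2v=1$, for which we follow Nitsche's proof of J\"orgens' theorem. The local coordinates $\zeta=y+\nabla v$ define a conformal structure which is quasiconformal to the standard one, and hence isomorphic to $\mathbb C^*$. On its universal cover $\mathbb C$, the function $\overline{y-\nabla v}$ is holomorphic in $\zeta$, and its derivative has modulus less than $1$. This derivative is therefore constant. The deck transformation multiplies it by $e^{-2i\theta}\neq1$, so it vanishes, and $D^2v=1$.
\end{proof}

\section{Surfaces with prescribed right metric}

Throughout this section and the next, $\varsigma=\pm1$ is a sign. Given $B\in\cL(h)$, we write $A:=B+\varsigma J$, and $m$ and $D$ for the associated metric and connection. Primes denote the same objects for the opposite sign.

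\subsection{First order isometric variations}
A \emph{variation} of $B$ is a bounded, smooth, self-adjoint field $\dot B$ with $d^\nabla\dot B=0$ and $\tr(B^{-1}\dot B)=0$. It changes $D$ by $\omega\times$, where $\omega:=J\dot B$ is a closed $\cE$-valued $1$-form. Around a puncture, $\cE$ has a bounded parallel timelike section. Its product with $\omega$ is a bounded closed form, so has zero period. Hence $[\omega]\in T_m\cT$, and this class is the variation of $m$.

Let $Y$ be a primitive of $\omega$ on $\tS$. Writing $Y=V+\varphi N$ and using \eqref{eq:conn} and $\tr\omega=0$, we find
\begin{equation}\label{eq:system}
\nabla\varphi=-A^*V,\qquad\dv V=-\varphi\tr B .
\end{equation}
So $\varphi$ solves the uniformly elliptic equation $\dv((A^*)^{-1}\nabla\varphi)=\varphi\tr B$.

Suppose that $[\omega]=e_\nu(m)$. Then there is a unique choice of $Y$ for which $Y-Y^\nu$ is equivariant, and we put
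\[
w:=-\langle Y-Y^\nu,N\rangle .
\]
This function is continuous, since the jumps of $Y^\nu$ are orthogonal to $N$. It extends to $P$, since $\omega$ and $A$ are bounded and $Y^\nu$ is locally constant there.

\begin{lemma}\label{lem:positive}
If $\nu\neq0$, then $w>0$ on $S$. If $\nu=0$, then $\dot B=0$.
\end{lemma}

\begin{proof}
Suppose that $w$ attains a non-positive minimum at $p$. Near $p$, put $\psi:=-\langle Y-Y^\nu(p),N\rangle$. By \eqref{eq:convex}, $\psi\geq w$, with equality at $p$. Moreover $\psi$ solves the above elliptic equation. If $p\in P$, then $\psi=w$ is a Lipschitz weak solution across $p$, in a bilipschitz chart.

By the strong maximum principle $\psi$ is constant near $p$. Hence $w$ is constant near $p$ and equal to $\psi$, so that $\nu$ vanishes near $p$. By connectedness $\nu=0$, which proves the first assertion.

If $\nu=0$, then $V$ and $\varphi$ descend to $\dot S$, and \eqref{eq:system} gives
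\begin{equation}\label{eq:energy}
\dv(\varphi V)=-\varphi^2\tr B-h(BV,V).
\end{equation}
Integrating shows that $Y=0$, and so $\dot B=0$.
\end{proof}

We note two consequences, familiar for closed surfaces. First, $e_\nu(m)\neq0$ when $\nu\neq0$. Otherwise the lemma, with $h=m/2$, $B=1$ and $\dot B=0$, would give a bounded positive solution of $w''=w$ along a leaf. Second, every $\xi\in T_m\cT$ equals some $e_\nu(m)$. Indeed, write a curve tangent to $\xi$ as $E^{\nu_t}(m)$. By the first point $\nu_t/t$ is bounded as $t\downarrow0$, and any limit will do.

\subsection{Regular metrics}
Let $B_1,B_2\in\cL(h)$ give the same point $m\in\cT$. There is then a bounded $\mathrm{SO}_0(2,1)$ gauge transformation $G$ of $\cE$ with $D_1G=GD_2$. Write $GN=zN+V_1$ and $G^{-1}N=zN+V_2$, and let $R$ be the tangential block of $G$. Differentiating gives
\[
\nabla V_1+zA_1=RA_2,\qquad\nabla V_2+zA_2=R^*A_1 .
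\]
Put $Q:=z-R$. Taking traces yields
\begin{equation}\label{eq:herglotz}
\dv(V_1+V_2)=-\tr\big(Q(B_1+B_2)\big),\qquad
\dv(JV_1)=\varsigma\tr Q-\tr(JQB_2).
\end{equation}
The singular values of $R$ are $1$ and $z\geq1$. Hence, for every tangent vector $e$,
\begin{equation}\label{eq:Q}
|Qe|^2\leq2z\,h(Qe,e),
\end{equation}
and $\tr Q\geq0$, with equality only for $G=1$. Integrating the first identity of \eqref{eq:herglotz} therefore gives $G=1$, so $B_1=B_2$.

\begin{lemma}\label{lem:diffeo}
For regular $h$, the set $\cL(h)$ is a manifold and $m^\pm:\cL(h)\to\cT$ are diffeomorphisms. Along a path as in Lemma \ref{lem:approx}(2), their inverses vary continuously in the $C^1_{\mathrm{loc}}$ sense.
\end{lemma}

\begin{proof}
We have just proven injectivity. Write $B=b+\sqrt{-1-K-\det b}$ with $b$ traceless. By Lemma \ref{lem:regcompact} and elliptic regularity, $\cL(h)$ is the zero set of the smooth map $b\mapsto r\,d^\nabla B$ from $C_*^{1,\alpha}$ to $C_*^{0,\alpha}$.

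Its linearization is elliptic, since no self-adjoint $\dot B$ of rank one satisfies $\tr(B^{-1}\dot B)=0$. Scaling the coefficient $b$ to $0$ deforms it, through elliptic operators, to the operator $\bar\partial$ on quadratic differentials. By Lemma \ref{lem:regcompact}, all these operators are asymptotic to $\bar\partial$ at $P$.

Near $p_i$, bounded traceless fields correspond to differentials $q\,(d\log z)^2$ with $q=O(|z|^{\theta_i/\pi})$. The weight $\theta_i/\pi\in(0,1)$ is not an integer, so the operators are Fredholm with a common index \cite{LM}. The kernel of $\bar\partial$ consists of the holomorphic quadratic differentials with at most simple poles at $P$. Its cokernel is dual to the holomorphic vector fields vanishing on $P$, and is zero. So the index is $\dim\cT$.

By Lemma \ref{lem:positive}, the kernel of the linearization injects into $T_m\cT$. The linearization is therefore onto, and $m^\pm$ are local diffeomorphisms. They are proper by Lemmas \ref{lem:energy} and \ref{lem:regcompact}, and hence surjective whenever $\cL(h)$ is non-empty. Along a path of metrics, non-emptiness is an open condition by the implicit function theorem. It is closed by the same two lemmas, applied with $m^+$ fixed, and it holds when $K=-2$, with $B=1$. The implicit function theorem also gives the last assertion.
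\end{proof}

We define $\Phi_h^\pm:=m^\mp\circ(m^\pm)^{-1}$. By (F2), $\Phi_h^+$ sends the right metric of a regular past-convex embedding of $h$ to its left metric, and $\Phi_h^-$ does the same for future-convex embeddings.

\subsection{General metrics}\label{ss:onegeneral}

\begin{lemma}\label{lem:stable}
Let $f$ embed $(S,d)$ isometrically onto a convex surface in a spacetime with right metric $\rho$. Let $h_j\to d$, and let $f_j$ be the regular embedding of $h_j$ with the same direction of convexity and right metric $\rho$. Then, up to isometries, $f_j\to f$.
\end{lemma}

\begin{proof}
By Lemmas \ref{lem:energy} and \ref{lem:limit}, it suffices to identify the limit of a convergent subsequence. Lemmas \ref{lem:smooth} and \ref{lem:approx}(3) give a second sequence of regular surfaces with right metric $\rho$, which converges to $f$ and whose metrics also tend to $d=e^{2u}m_0$. We suppress the index $j$ and denote the data of the two sequences by $(h_i,B_i)$, for $i=1,2$, with conformal factors $e^{2u_i}$.

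Put $\hat u:=\min(u_1,u_2)$ and $\hat h:=e^{2\hat u}m_0$. Identify $(T\dot S,h_i)$ with $(T\dot S,\hat h)$ by the positive self-adjoint isometry $\iota_i$. This is $e^{u_i-\hat u}$ times a field tending smoothly to the identity. The field $\hat B_i:=e^{u_i-\hat u}\iota_iB_i\iota_i^{-1}$ is positive and $\hat h$-self-adjoint. Since $\hat u\leq u_i$, the integral $\int\tr\hat B_i\,da_{\hat h}$ is bounded.

Compare $D_i$ with the connection defined by \eqref{eq:conn} from $\hat h$ and $\hat B_i+\varsigma J$. The $L^1(\hat h)$ norm of their difference is at most
\[
C\int\big(|du_i-d\hat u|+|e^{u_i}-e^{\hat u}|\big)\,da_{m_0}
+o(1)\Big(1+\int|du_i|\,da_{m_0}+\int\tr\hat B_i\,da_{\hat h}\Big).
\]
This tends to $0$, because $u_1$ and $u_2$ both converge to $u$ in $W^{1,1}$.

The gauge transformations $G$ between $D_2$ and $D_1$ are bounded at a base point, since they conjugate convergent holonomies with non-elementary limits. By Lemma \ref{lem:limit}(1) they are uniformly bounded everywhere. So \eqref{eq:herglotz} holds for $\hat h$ and $\hat B_i$, up to errors tending to $0$ in $L^1$. The first identity gives $\int\tr(Q\hat B_2)\to0$. By \eqref{eq:Q}, applied to the eigenvectors of $\hat B_2$,
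\[
|\tr(JQ\hat B_2)|^2\leq2z\,\tr\hat B_2\,\tr(Q\hat B_2).
\]
The second identity and Cauchy--Schwarz now give $\int\tr Q\,da_{\hat h}\to0$. Hence $G\to1$ in measure.

The Maurer--Cartan forms of the two sequences, which are the forms $\iota_i$ read in parallel trivializations, therefore have the same weak limit. So the limiting immersions differ by an isometry.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:one}]
Choose $h_j\to d$, and let $f_j$ be the regular embeddings with right metric $\rho$ given by Lemma \ref{lem:diffeo}. By Lemmas \ref{lem:energy} and \ref{lem:limit}, they subconverge to an embedding of the required kind. By Lemma \ref{lem:stable} it is the only one. If $d$ is regular, it is therefore the regular embedding given by Lemma \ref{lem:diffeo}.
\end{proof}

\section{The twist inequality}

Let $B\in\cL(h)$ and $\Phi:=\Phi_h^\varsigma$, so that $\Phi(m)=m'$. For $\nu\in\ML$, put
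\[
F(\nu):=\varsigma\,d\ell_\nu\big(d\Phi(e_\nu(m))\big).
\]
By Lemma \ref{lem:diffeo}, there is a unique variation with $[\omega]=e_\nu(m)$. We write $w=w_\nu$ for the associated function. For fixed $B$, both $F(\nu)$ and $w_\nu$ are continuous in $\nu$.

\subsection{Closed geodesics}
Along a unit speed $m'$-geodesic $c$ in $\tS$, put
\[
a:=JA'\dot c,\qquad\mu_c:=2h(B\dot c,\dot c)\,ds .
\]
The field $a$ is unit and $\nabla$-parallel. Since $A-A'=2\varsigma J$, formula \eqref{eq:conn} gives
\begin{equation}\label{eq:a}
D'a=0,\qquad Da=\varsigma N\mu_c .
\end{equation}
In a $D$-parallel trivialization, $a$ is thus a timelike curve of unit spacelike vectors. In particular
\begin{equation}\label{eq:nested}
\langle a(s_1),a(s_2)\rangle\geq1 .
\end{equation}
The same statements hold for $m$-geodesics, with the primes exchanged and $\varsigma$ reversed.

The following lemma is what allows us to work with a developing map which is not injective.

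\begin{lemma}\label{lem:visible}
Let $c$ and $g$ be lifts, invariant under the same deck transformation, of the $m'$-geodesic and the $m$-geodesic in the class of a simple closed curve $\gamma\in\ML$. Let $L_s$ be the maximal $m$-geodesic of $\tS$ through $c(s)$ which develops into $a(s)^\perp$. Then $L_s$ crosses $g$.

Let $y(s)$ be the crossing point, identified with its arc length parameter. Let $\vartheta$ be the crossing angle, and let $t$ be the distance from $y(s)$ to $c(s)$ along $L_s$. Then $s\mapsto y$ is an equivariant diffeomorphism, and
\begin{equation}\label{eq:mu}
\mu_c=\frac{\sin\vartheta}{\cosh t}\,dy,\qquad\Big|\frac{d\vartheta}{dy}\Big|\leq1,\qquad\mu_g\leq2\sin\vartheta\,dy',
\end{equation}
where $dy'$ is a measure on $g$ of mass $\ell_\gamma(m')$ per period.
\end{lemma}

\begin{proof}
Work in a $D$-parallel trivialization, with developing map $x=N$. The geodesic $L_{s_0}$ is a component of $x^{-1}(a(s_0)^\perp)$. It is thus a properly embedded line, and it separates the plane $\tS$. By \eqref{eq:a},
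\[
\langle a(s_0),x(c(s))\rangle=-\varsigma\int_{s_0}^s\langle x(c(\sigma)),x(c(s))\rangle\,\mu_c(d\sigma).
\]
This has the sign of $\varsigma(s-s_0)$. Its modulus is at least $\mu_c([s_0,s])$, which tends to infinity with $|s|$ by periodicity. So $c$ crosses $L_{s_0}$ exactly once, and both its ends move infinitely far from $L_{s_0}$. Each point of $c$ is joined to $g$ by a path in $\tS$ of bounded length. Hence $g$ has points on both sides of $L_{s_0}$, and crosses it.

Differentiating $\langle a(s),x(y(s))\rangle=0$ gives the first formula of \eqref{eq:mu}. Let $a_g$ be the $D$-parallel unit normal of $g$. Differentiating $\cos\vartheta=\langle a,a_g\rangle$ gives $|d\vartheta|=\sinh t\,\mu_c$, and hence the second formula.

Exchanging the roles of $c$ and $g$ gives quantities $y',\vartheta',t'$ along $g$ with $\mu_g=\sin\vartheta'\,dy'/\cosh t'$. Transport $a(s)$ along $L_s$ to the point $y$, by $D$ to obtain $a_1$ and by $D'$ to obtain $a_2$. Since $L_s$ is an $m$-geodesic, \eqref{eq:nested} gives $\langle a_1,a_2\rangle\geq1$. In an orthonormal frame $(a_g,e,N)$ at $y$, and up to signs,
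\[
a_1=\cos\vartheta\,a_g+\sin\vartheta\,e,\qquad
a_2=\cos\vartheta'\,a_g+\sin\vartheta'\,(\cosh t'\,e+\sinh t'\,N).
\]
Thus $\sin\vartheta\sin\vartheta'\cosh t'\geq1-|\cos\vartheta'|\geq\frac12\sin^2\vartheta'$, which is the third formula.
\end{proof}

Now let $\nu$ be a weighted simple closed curve. With $c$ and $y$ as above, put
\[
Z(s):=Y(c(s))-Y^\nu(y(s)),\qquad\psi:=-\langle Z,N\rangle .
\]
The points $y(s)$ and $c(s)$ are joined by a segment of $L_s$. So \eqref{eq:convex} applies, and with Lemma \ref{lem:positive} it gives
\begin{equation}\label{eq:psi}
\psi=w(c(s))+\int\sin\alpha\,\sinh(t-\tau)\,d\nu>0 .
\end{equation}

\begin{lemma}\label{lem:formula}
With the integral taken over one period,
\[
\Big|\,\varsigma\,d\ell_\gamma\big(d\Phi(e_\nu)\big)-\int\psi\,\frac{\sin\vartheta}{\cosh t}\,dy\,\Big|\leq i(\gamma,\nu).
\]
\end{lemma}

\begin{proof}
The first variation of the $m'$-length of $\gamma$ is $\int h(\dot B\dot c,A'\dot c)\,ds=\int_c\langle\omega,a\rangle$. By \eqref{eq:a},
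\[
d\langle Z,a\rangle=\langle\omega,a\rangle-\varsigma\,\psi\,\mu_c-\langle d(Y^\nu\circ y),a\rangle .
\]
The function $\langle Z,a\rangle$ is periodic. The last term has one atom at each transverse crossing of $g$ with $\nu$. This atom is the weight of $\nu$ times the product of two unit vectors tangent to $\hyp$ at $x(y)$. Integrating and using \eqref{eq:mu} proves the lemma.
\end{proof}

\subsection{Uniform estimates}

\begin{theorem}\label{thm:twist}
We have $F(\nu)>0$ for every $\nu\neq0$. Moreover, consider any sequence of regular surfaces for which $m$ and $m'$ stay in a compact subset of $\cT$ and $\cH(B)$ is bounded. Along this sequence:
\begin{enumerate}
\item the differentials $d_m\Phi$ are bounded;
\item if $e_{\nu_1}(m)=-e_{\nu_2}(m)$ are unit vectors and $F(\nu_1)+F(\nu_2)\to0$, then $\cH(B)\to0$.
\end{enumerate}
\end{theorem}

\begin{proof}
We normalize all laminations by $|e_\nu(m)|=1$, so that they range over a compact set. If $e_{\nu_1}=-e_{\nu_2}$, then
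\[
w_{\nu_1}+w_{\nu_2}=\langle Y^{\nu_1}+Y^{\nu_2},x\rangle,
\]
where the additive constant is fixed by equivariance. As a function on $(S,m)$, the right-hand side does not involve $(h,B)$. It depends continuously on $(m,\nu_1,\nu_2)$, and is positive by Lemma \ref{lem:positive}. Hence
\begin{equation}\label{eq:thick}
C^{-1}\leq w_{\nu_1}+w_{\nu_2}\leq C .
\end{equation}
In particular every $w_\nu$ is bounded by $C$.

Geodesic segments of unit length have bounded $\nu$-mass, so \eqref{eq:psi} gives $\psi/\cosh t\leq w+\int e^{-\tau}d\nu\leq C$. By Lemma \ref{lem:formula}, $d\ell_\gamma(d\Phi(e_\nu))$ is bounded for each fixed $\gamma$. By density of weighted curves, this proves (1).

We will show that $F(\nu)\geq0$ and that, along any sequence as in the statement,
\begin{equation}\label{eq:claim}
F(\nu)\to0\quad\Longrightarrow\quad\int w_\nu^2\tr B\,da_h\to0 .
\end{equation}
Applied to a constant sequence, this gives $F(\nu)>0$. Combined with \eqref{eq:thick}, it gives (2).

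By continuity we may assume that $\nu$ is a simple closed curve $\gamma$ with weight $\varpi$. Put $\sigma:=\varpi\,dy$ on the closed $m$-geodesic $g$. By Lemma \ref{lem:formula},
\begin{equation}\label{eq:F}
F(\nu)=\int\psi\,\frac{\sin\vartheta}{\cosh t}\,d\sigma\geq0 .
\end{equation}

\emph{Step 1: the functions $w$ are equicontinuous for $m$, away from $P$.} With $\varphi=-\langle Y,x\rangle$, we have
\[
T:=\Hess_m\varphi-\varphi\,m=-h(\omega\,\cdot,A\,\cdot).
\]
Since $\tr(B^{-1}\dot B)=0$, we have $\det\dot B\leq0$, and so $\det T\leq0$. Patch the functions $-\langle Y^\nu(p),x\rangle$, for finitely many orbits of points $p$, with a fixed partition of unity which is constant near $P$. This gives a smooth function $\varphi_0$ on $\tS$ such that $\chi:=\varphi-\varphi_0$ descends to $S$ and $\chi-w$ is uniformly Lipschitz. The tensor $T_0:=\Hess_m\varphi_0-\varphi_0m$ vanishes near $P$ and is uniformly bounded in $C^1$.

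By Bochner's formula, $\int\det\Hess_m\chi=-\frac12\int|d\chi|^2$. Expanding the determinant and integrating by parts gives
\[
0\geq\int\det T\,da_m\geq\int\Big(\tfrac12|d\chi|^2+\chi^2\Big)da_m-C\|\chi\|_{H^1}-C .
\]
So $\chi$ is bounded in $H^1$. In the Klein model of $\hyp$, the Euclidean Hessian of $\varphi/x_0$ is proportional to $T$, so it has non-positive determinant. Hence $\varphi/x_0$ satisfies the maximum and minimum principles on every disc. The Courant--Lebesgue lemma now gives a uniform modulus of continuity.

\emph{Step 2: for each $\epsilon>0$, the set $\Omega_\epsilon:=\{y\in g:w(y)\sin\vartheta(y)>\epsilon\}$ satisfies $\sigma(\Omega_\epsilon)\to0$.} In this step constants may depend on $\epsilon$. On $\Omega_\epsilon$, both $w$ and $\sin\vartheta$ are bounded below. Fix $\delta>0$ small in terms of $\epsilon$.

If $t\leq\delta$, then $\psi\geq w(c(s))\geq\epsilon/2$ by Step 1, so the integrand of \eqref{eq:F} is bounded below. If $t>\delta$, let $n(y)$ be the $\nu$-mass of the closed initial segment of length $\delta/2$ of $[y,c(s)]$. Nearby disjoint geodesics are almost parallel, so $\sin\alpha$ is bounded below on this segment. By \eqref{eq:psi}, the integrand is then at least $n(y)/C$.

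Cover $g$ by a bounded number of discs of radius much smaller than $\epsilon\delta$. The strands of $g$ meeting one disc are almost parallel and linearly ordered. The segment issuing from a point of $\Omega_\epsilon$ in the disc crosses all the strands on one side of that point. So the points with $n(y)<\eta$ lie on the first or last strands, whose total weight is at most $2\eta$. Therefore $\sigma(\Omega_\epsilon)\leq C(\eta+F(\nu)/\eta)$ for all $\eta\in(0,1)$, which proves the claim.

\emph{Step 3: $\varpi\int_gw\,\mu_g\to0$.} We first bound the $\mu_g$-mass of a short arc. Write the $D$-parallel section $a_g$ as $V_0+kN$, so that $\dv V_0=-k\tr B$ by \eqref{eq:system}. The flux of $V_0$ across $g$ is $\frac12\mu_g$. Let $\beta$ be a cut-off function of fixed size for $m$, so that $|d\beta|_h\leq C(1+\tr B)$. Integrating $\dv(\beta V_0)$ over a half-disc bounded by $g$ shows that the arc has mass at most $C(\Ar+\cH(B))$.

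By Step 1 and \eqref{eq:mu}, we may cut $g$ into arcs, of length comparable to a constant depending only on $\epsilon$, on each of which $w\sin\vartheta$ varies by less than $\epsilon$. The arcs meeting $\Omega_{2\epsilon}$ lie in $\Omega_\epsilon$. By Step 2, their number times $\varpi$ tends to $0$, and hence so does their contribution. On the other arcs $w\,\mu_g\leq4\epsilon\,dy'$ by \eqref{eq:mu}, so these contribute at most $4\epsilon\,\ell_\nu(m')$. Now let $\epsilon\to0$.

\emph{Step 4.} Write $Y-Y^\nu=V+wN$. Off $g$, identity \eqref{eq:energy} holds for $w$ and $V$. Across $g$, the field $V$ jumps by $\pm\varpi a_g$. The divergence theorem gives
\[
\int w^2\tr B\,da_h\leq\frac\varpi2\int_gw\,\mu_g ,
\]
and \eqref{eq:claim} follows from Step 3.
\end{proof}

\section{Rigidity}

\subsection{Regular metrics}
By (F2), regular solutions of the problem for $(h_-,h_+)$ correspond to solutions $\rho\in\cT$ of
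\begin{equation}\label{eq:main}
\Phi^+_{h_+}(\rho)=\Phi^-_{h_-}(\rho).
\end{equation}

\begin{theorem}\label{thm:regular}
For regular $h_\pm$, equation \eqref{eq:main} has exactly one solution. This solution is infinitesimally rigid, in the sense that $d\Phi^+_{h_+}-d\Phi^-_{h_-}$ is invertible there.
\end{theorem}

\begin{proof}
By Theorem \ref{thm:twist}, for all $\rho$ and all $\nu\neq0$, the function
\[
s\mapsto\ell_\nu\big(\Phi^+_{h_+}(E^{s\nu}\rho)\big)-\ell_\nu\big(\Phi^-_{h_-}(E^{s\nu}\rho)\big)
\]
has positive derivative. It cannot vanish at both $s=0$ and $s=1$, so uniqueness follows from the earthquake theorem. Every tangent vector is some $e_\nu$, so infinitesimal rigidity follows as well.

For $h_-=h_+=m/2$, with $m$ hyperbolic, $B_\pm=1$ is a solution. Join this pair to the given one by Lemma \ref{lem:approx}(2). Along the path, solvability is an open condition by infinitesimal rigidity. It is closed by Lemmas \ref{lem:two} and \ref{lem:regcompact}. This proves existence.
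\end{proof}

\subsection{General metrics}\label{ss:general}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Choose $h_j^\pm\to d_\pm$ as in Lemma \ref{lem:approx}(1). Write $\Phi_j^\pm:=\Phi^\pm_{h_j^\pm}$, and let $\rho_j$ be the solution of \eqref{eq:main} for these metrics.

\emph{Existence.} Apply Lemmas \ref{lem:energy} and \ref{lem:limit}(3) to the embeddings of $h_j^\pm$ with some fixed right metric. After passing to a subsequence, $h_j^-$ and $h_j^+$ are then uniformly bilipschitz. By Lemma \ref{lem:two}, the two surfaces corresponding to $\rho_j$ have bounded total mean curvature. By Lemma \ref{lem:limit}, they subconverge to convex embeddings of $d_-$ and $d_+$ in spacetimes with the same left and right metrics. These spacetimes coincide by (F2).

\emph{Uniqueness.} Consider any solution, with right metric $\rho$ and left metric $\rho'$. By Theorem \ref{thm:one}, it is determined by $\rho$. So it suffices to show that $\rho_j\to\rho$.

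Suppose first that $d_-$ and $d_+$ are both hyperbolic and represent $\rho$. Then the $h_j^\pm$ are multiples of them, umbilic surfaces solve the regular problem, and $\rho_j=\rho$. Assume from now on that this is not the case.

By Lemma \ref{lem:stable}, $\Phi_j^\pm(\rho)\to\rho'$. By Lemmas \ref{lem:energy} and \ref{lem:limit}, the hypotheses of Theorem \ref{thm:twist} hold for the embeddings of $h_j^\pm$ whose right metric lies in a compact neighbourhood of $\rho$. In particular the maps $\Phi_j^\pm$ are uniformly Lipschitz there. In charts about $\rho$ and $\rho'$, put $\Psi_j:=\Phi_j^+-\Phi_j^-$, so that $\Psi_j(\rho)\to0$.

We claim that, for some $c>0$ and all large $j$, we have $|d\Psi_j(\xi)|\geq c|\xi|$ on a fixed ball about $\rho$. Otherwise, along a subsequence, there are unit vectors $\xi_j$, based at points tending to $\rho$, such that $d\Phi_j^+(\xi_j)$ and $d\Phi_j^-(\xi_j)$ have a common limit $\xi'$. Write $\xi_j=e_{\nu_{1,j}}=-e_{\nu_{2,j}}$. We may assume that $\nu_{k,j}\to\nu_k$ for $k=1,2$. Let $F_j^\pm$ be the function $F$ for the corresponding embedding of $h_j^\pm$. Then
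\[
F_j^\pm(\nu_{1,j})\to\pm d\ell_{\nu_1}(\xi'),\qquad F_j^\pm(\nu_{2,j})\to\mp d\ell_{\nu_2}(\xi').
\]
All four sequences are positive, so all four tend to $0$. By Theorem \ref{thm:twist}(2), the total mean curvatures of both surfaces tend to $0$. By Lemma \ref{lem:limit}, each of $d_\pm$ is then the metric of a totally geodesic surface in a spacetime with right metric $\rho$. Thus both are hyperbolic and represent $\rho$, contrary to our assumption. This proves the claim.

For large $j$, the segment from $\Psi_j(\rho)$ to $0$ can therefore be lifted through $\Psi_j$. This yields a zero of $\Psi_j$ within distance $|\Psi_j(\rho)|/c$ of $\rho$. By Theorem \ref{thm:regular} this zero is $\rho_j$, and so $\rho_j\to\rho$.

\emph{Position of the surfaces.} By Lemma \ref{lem:smooth} and (F3), $\Sigma_-$ lies in the closed past of $\Sigma_+$. Suppose that they meet. Near a common point, a convex graph then lies below a concave one and touches it, so the two agree and are flat. By connectedness $\Sigma_-=\Sigma_+$ is totally geodesic, and $d_\pm$ define the same point of $\cT$. Conversely, for such metrics the totally geodesic surface is a solution, and hence the only one.
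\end{proof}

\subsection{Convex cores}

\begin{proof}[Proof of Corollary \ref{cor:core}]
The boundary components of the convex core are convex surfaces with metrics in $\cT$ \cite[Lemma 1.5]{BS}. Injectivity thus follows from Theorem \ref{thm:main}.

Given $m_\pm\in\cT$, let $M$ and $\Sigma_\pm$ be as in Theorem \ref{thm:main}, and let $\rho$ be the right metric of $M$. By the earthquake theorem, $m_+=E^\lambda(\rho)$ for some $\lambda$. By Mess' relations, which hold with particles \cite[Section 6]{BS}, the spacetime with left metric $E^{2\lambda}(\rho)$ and right metric $\rho$ induces $m_+$ on the future boundary of its convex core. By Theorem \ref{thm:one}, this spacetime is $M$ and this surface is $\Sigma_+$. The same argument applies to $\Sigma_-$, which proves surjectivity.
\end{proof}

\end{document}
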